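\documentclass[reqno,a4paper,11pt]{amsart}

\numberwithin{equation}{section}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fy}{\mathfrak y}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
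\DeclareMathOperator{\lspan}{span}

\allowdisplaybreaks

\begin{document}

\title[Subexponential ambiguity in Fourier phase retrieval]{Subexponential ambiguity in Fourier phase retrieval under unimodular constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite abelian group of order $N$ and let $\Theta$ be a fixed finite group of roots of unity. We prove that at most $e^{o(N)}$ of the $|\Theta|^N$ signals $G\to\Theta$ can share one Fourier modulus. The bound is uniform in the group and in the data, and it also holds for integer signals of energy $O(N)$. In particular, every family of mutually homometric subsets of $G$ has $2^{o(N)}$ members, and $G$ contains $2^{o(N)}$ difference sets. For $\Theta=\{1,-1\}$, $G=\F_2^n$ and constant Fourier modulus, the solutions are the bent functions. We show that their number $b_n$ satisfies $\log b_n=O(n^22^{n-\sqrt{n/2\pi}})$, whereas earlier upper bounds for $\log b_n$ were of order $2^n$. This disproves Tokareva's conjecture that every Boolean function of degree at most $n/2$ is a sum of two bent functions. The proofs confine the solutions to a few cosets of lattices without large dense sublattices, and count them by a reverse Minkowski inequality.
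\end{abstract}

\maketitle

\section{Introduction and main results}

Let $G$ be a finite abelian group of order $N$ with character group $\widehat G$. For $f\in\C^G$ write
$$
\hat f(\chi)=\sum_{g\in G}f(g)\chi(g),\qquad \|f\|^2=\sum_{g\in G}|f(g)|^2 .
$$
The coefficients $\hat f(\chi)$ determine $f$, but their moduli do not. Each coefficient may be rotated at will, so the signals that fit the data form a torus. In applications this freedom is limited by a constraint on the values of $f$. In the equal-atom model of X-ray crystallography $f$ is the indicator function of a set, and in sequence design the values of $f$ are roots of unity. This paper is about how much ambiguity survives such a constraint.

A general framework for unimodular constraints was introduced by Liehr and Szczepanski \cite{LS}. Let $\Theta$ be a subset of the unit circle $\T$. A system of vectors does $\Theta$-phase retrieval if any two signals whose coefficients agree up to factors in $\Theta$, chosen separately for each coefficient, agree up to a single factor in $\Theta$. For finite $\Theta$ with at least three elements and $N\ge2$, they proved that $2N$ vectors are necessary in $\C^N$ and that $2N$ generic vectors suffice \cite[Theorem 1.9 and Corollary 1.10]{LS}.

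The classical system of this size is far from generic. It is the system of the Pauli problem, formed by the $N$ point masses and the $N$ characters, and for it uniqueness can fail badly. The natural question is then how many solutions there can be. We study it in a stronger form, with no restriction on the Fourier phases.

\begin{definition}
For $h\in\C^G$ and $\Theta\subseteq\T$, let
$$
\cA_\Theta(h)=\{f\in\C^G: f(g)\in\Theta h(g)\text{ for all }g\in G,\ \ |\hat f|=|\hat h|\}.
$$
For $h\in\Z^G$, let
$$
\cA(h)=\{f\in\Z^G:|\hat f|=|\hat h|\}.
$$
\end{definition}

The set $\cA_\Theta(h)$ contains every $\Theta$-ambiguity of $h$ for the Pauli system. The condition $|\hat f|=|\hat h|$ says that $f$ and $h$ have the same autocorrelation
$$
a_f(u)=\sum_{g\in G}\overline{f(g)}f(g+u).
$$
Two subsets of $G$ whose indicator functions have the same autocorrelation are called \emph{homometric}.

The study of homometric subsets of cyclic groups goes back to Patterson \cite{Patterson}, and their algebraic structure was described by Rosenblatt and Seymour \cite{RS}. Lemke, Skiena and Smith \cite{LSS} studied the size of homometric families, which is polynomial in the number of points on the line but can be superpolynomial on the circle. Much recent work treats sparse or generic signals \cite{BE,ES,GR,ZZ}. Our concern is the worst case, where neither assumption is available. The obvious bound for the number of solutions is exponential in $N$, and our main result shows that this is never the true order.

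\begin{theorem}\label{thm:main}
Let $G$ be a finite abelian group of order $N$, let $\kappa>0$, and let $h\in\Z^G$ satisfy $\|h\|^2\le\kappa N$.
\begin{enumerate}
\item There are absolute constants $C$ and $N_0$ such that for $N\ge N_0$,
$$
\log|\cA(h)|\le C(1+\kappa)\,N\,\frac{\log\log\log N}{\sqrt{\log\log N}}.
$$
\item If $G$ is a product of at most $k$ cyclic groups, then for $N\ge N_0(k)$,
$$
\log|\cA(h)|\le C_k(1+\kappa)\,N\,\frac{(\log\log N)^2}{\log N}.
$$
\end{enumerate}
\end{theorem}

The second part covers the periodic grids of crystallography. Nothing is assumed about $h$ apart from the bound on its energy, and this assumption cannot be dropped. Indeed, if $G=\F_2^n$ and $h=N\delta_0$, then all $2^N$ signals $\sum_\chi\pm\chi$ belong to $\cA(h)$.

Unimodular constraints reduce to the integer case on a slightly larger group.

\begin{corollary}\label{cor:theta}
Let $\Theta$ be the group of $\nu$-th roots of unity and let $\kappa>0$. If every value of $h\in\C^G$ is an integer multiple of an element of $\Theta$, and $\|h\|^2\le\kappa N$, then for $N\ge N_0$,
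$$
\log|\cA_\Theta(h)|\le C_{\nu,\kappa}\,N\,\frac{\log\log\log N}{\sqrt{\log\log N}}.
$$
In particular, at most $e^{o(N)}$ signals $G\to\Theta$ have the same Fourier modulus.
\end{corollary}

Thus a $\Theta$-valued signal, which takes $N\log_2|\Theta|$ bits to describe, is always determined by its Fourier modulus together with $o(N)$ further bits. The next statement records the consequences for sets. Recall that $D\subseteq G$ is a \emph{difference set} if all nonzero elements of $G$ have the same number of representations as a difference of two elements of $D$.

\begin{corollary}\label{cor:sets}
Uniformly over all abelian groups $G$ of order $N$, the following hold.
\begin{enumerate}
\item Every family of mutually homometric subsets of $G$ has at most $2^{o(N)}$ members.
\item The group $G$ contains at most $2^{o(N)}$ difference sets.
\end{enumerate}
\end{corollary}

The most studied instance of the counting problem is $\Theta=\{1,-1\}$ and $G=\F_2^n$ with $n$ even. A function $f:\F_2^n\to\{1,-1\}$ is \emph{bent} if $|\hat f|=2^{n/2}$ everywhere \cite{Rothaus}. If $h$ is bent, then $\cA_\Theta(h)$ is the set of all bent functions, and this is exactly the sign retrieval class of $h$ for the Pauli system.

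Estimating the number $b_n$ of bent functions is a long-standing problem \cite{CM}. The Maiorana--McFarland construction \cite{McFarland} and its refinements \cite{PTT,Haugland} give lower bounds for $\log b_n$ of order $n2^{n/2}$. Rothaus's bound on the algebraic degree gives $\log_2b_n\le(\frac12+o(1))2^n$, with a lower-order improvement in \cite{CK}. The best upper bound known to us is Potapov's $\log_2b_n\le(\frac{11}{32}+o(1))2^n$ \cite{Potapov}. In this case our method gives much more than Theorem \ref{thm:main}.

\begin{theorem}\label{thm:bent}
There is an absolute constant $C$ such that for every even $n\ge2$,
$$
\log b_n\le C\,n^2\,2^{\,n-\sqrt{n/(2\pi)}}.
$$
\end{theorem}

Identify $f=(-1)^F$ with the Boolean function $F:\F_2^n\to\F_2$. Tokareva \cite{Tokareva} conjectured that every Boolean function of degree at most $n/2$ is a sum of two bent functions. This would imply $\log_2b_n\ge2^{n-2}$, so that the earlier upper bounds would have the correct order. Theorem \ref{thm:bent} refutes the conjecture in a strong form.

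\begin{corollary}\label{cor:tokareva}
As $n\to\infty$ through even integers, the proportion of Boolean functions of degree at most $n/2$ that are sums of at most $2^{\sqrt n/3}$ bent functions tends to zero. In particular, Tokareva's conjecture is false for all large even $n$.
\end{corollary}

These results do not determine the true size of the largest ambiguity set. For binary signals on $\F_2^n$, its logarithm lies between a multiple of $\sqrt N\log N$ and $o(N)$, and closing this gap remains open. The method also needs $\Theta$ to be finite, and it gives no information about $\Theta=\T$.

The starting point of the proof is classical. The Fourier coefficients of all solutions divide the same cyclotomic integers, a fact that underlies Turyn's theory of difference sets \cite{Turyn}. Recording the complete factorizations may split the solutions into exponentially many classes. We record only a small part of them, chosen so that each class lies in a coset of a lattice with no large dense sublattice. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RSD} shows that such a lattice has few short vectors. If most characters of $G$ have large order, the recorded part is small because the relevant prime ideals have large norm. Otherwise we use the congruences between the Fourier coefficients of an integer signal, which allow us to record information on a sparse set of characters only.

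\textbf{Outline.}
Section \ref{sec:lattices} contains the lattice point estimates. Section \ref{sec:congruence} studies lattices defined by congruences on the Fourier transform and proves Theorem \ref{thm:bent} and Corollary \ref{cor:tokareva}. Section \ref{sec:ideals} bounds the cost of recording part of a factorization. Section \ref{sec:proof} combines these ingredients to prove Theorem \ref{thm:main} and Corollaries \ref{cor:theta} and \ref{cor:sets}. Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line.

\section{Lattices with few short vectors}\label{sec:lattices}

\subsection{The canonical filtration}

A lattice is a discrete subgroup $L$ of a Euclidean space. Its determinant $\det L$ is its covolume in its own span, and $\det\{0\}=1$. A sublattice $L'\subseteq L$ is primitive if $L'=L\cap\lspan L'$. In that case $L/L'$ denotes the orthogonal projection of $L$ onto the orthogonal complement of $L'$, and $\det L=\det L'\cdot\det(L/L')$.

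A lattice is \emph{stable} if it has determinant $1$ and all its sublattices have determinant at least $1$. Orthogonal sums of stable lattices are stable. We use the canonical filtration of Stuhler and Grayson \cite{Stuhler,Grayson}; see also \cite[Section 2]{RSD}. Every nonzero lattice has a unique chain of primitive sublattices
\begin{equation}\label{eq:filtration}
\{0\}=L_0\subsetneq L_1\subsetneq\dots\subsetneq L_k=L
\end{equation}
such that $e^{-\mu_i}(L_i/L_{i-1})$ is stable for some real numbers $\mu_1<\dots<\mu_k$. These numbers are the \emph{slopes} of $L$, and we put $n_i=\rank(L_i/L_{i-1})$. Every sublattice $L'$ satisfies
\begin{equation}\label{eq:minslope}
\log\det L'\ge\mu_1\rank L'.
\end{equation}

Uniqueness has two standard consequences; compare \cite{GaudronRemond}. First, each $L_i$ is invariant under all isometries of $L$. Hence $k=1$ whenever the isometry group acts irreducibly on $L\otimes\Q$. Second, an orthogonal sum of copies of $L$ has the same slopes as $L$.

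\subsection{Reverse Minkowski inequalities}

For $s>0$ let
$$
\rho_s(L)=\sum_{z\in L}e^{-\pi\|z\|^2/s^2}.
$$
The following result is \cite[Theorem 1.2]{RSD}.

\begin{theorem}[Regev and Stephens-Davidowitz]\label{thm:RSD}
Let $L$ be a lattice of rank $n\ge1$ all of whose sublattices have determinant at least $1$, and let $t=10(\log n+2)$. Then $\rho_{1/t}(L)\le3/2$.
\end{theorem}

This is all that Theorem \ref{thm:bent} requires. For Theorem \ref{thm:main} the factor $\log n$ is too costly, while an exponentially large bound with a small rate is acceptable. We obtain such a bound by running the argument of \cite{RSD} with a different input from convex geometry.

Let $\gamma_s$ be the Gaussian probability measure on $\R^n$ with density $s^{-n}e^{-\pi\|x\|^2/s^2}$, and let $\cV(L)$ be the Voronoi cell of $L$. We quote three facts from \cite[Sections 2--4]{RSD}. The third one rests on a theorem of Bobkov \cite{Bobkov}.
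\begin{enumerate}
\item[(a)] One has $\rho_s(L)\gamma_s(\cV(L))\le1$. If $L'\subseteq L$ is primitive, then $\rho_s(L)\le\rho_s(L')\rho_s(L/L')$.
\item[(b)] The stable lattices in $\R^n$ form a compact subset of the space of lattices of determinant $1$, and $\gamma_s(\cV(\cdot))$ is continuous on this space. A lattice $L$ on the boundary of this subset has a primitive sublattice $L'$ with $0<\rank L'<n$ such that $L'$ and $L/L'$ are stable. Moreover,
$$
\gamma_s(\cV(L))\ge\gamma_s(\cV(L'))\,\gamma_s(\cV(L/L')).
$$
\item[(c)] If $L$ is a local minimizer of $\gamma_s(\cV(\cdot))$ among lattices of determinant $1$, then $\gamma_s(\cV(L))\ge\gamma_s(A\cV(L))$ for all $A\in\mathrm{SL}_n(\R)$.
\end{enumerate}
We also use Pisier's theorem on regular ellipsoids \cite[Chapter 7]{Pisier}, in the following form.
\begin{enumerate}
\item[(d)] For every symmetric convex body $K\subseteq\R^n$ there is a centered ellipsoid $D$ such that, for all $t\ge1$, the body $K$ can be covered by $e^{Cn/t}$ translates of $tD$, and $D$ can be covered by $e^{Cn/t}$ translates of $tK$.
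\end{enumerate}

\begin{proposition}\label{prop:RM}
For every lattice $L$ with canonical filtration \eqref{eq:filtration} and every $s>0$,
$$
\log\rho_s(L)\le C\sqrt s\,\sum_{i=1}^kn_ie^{-\mu_i/2}.
$$
\end{proposition}

\begin{proof}
\textbf{Step 1: Convex bodies.}
We show that there is an absolute $s_0>0$ such that every symmetric convex body $K\subseteq\R^n$ of volume $1$ satisfies
\begin{equation}\label{eq:body}
\sup_{A\in\mathrm{SL}_n(\R)}\gamma_s(AK)\ge e^{-C\sqrt s\,n},\qquad 0<s\le s_0.
\end{equation}
After a map in $\mathrm{SL}_n(\R)$, the ellipsoid in (d) is $RB$, where $B$ is the unit ball. Taking $t=1$ gives $1\le e^{Cn}\mathrm{vol}(RB)$. Hence $R\ge c_1\sqrt n$ for an absolute constant $c_1\in(0,1]$.

Let $s\le s_0\coloneqq c_1^2$ and $t=c_1/\sqrt s\ge1$. By (d), the ball $\sqrt{ns}\,B\subseteq(R/t)B$ is covered by $e^{C\sqrt s\,n}$ translates of $K$. Each of these has measure at most $\gamma_s(K)$, by Anderson's inequality \cite{Anderson}. The mean of $\|x\|^2$ under $\gamma_s$ is $ns^2/(2\pi)$, so Markov's inequality gives
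$$
\gamma_s(\sqrt{ns}\,B)\ge1-\frac{s}{2\pi}\ge e^{-\sqrt s}.
$$
This proves \eqref{eq:body}.

\textbf{Step 2: Stable lattices.}
Fix $s\le s_0$. We prove by induction on $n$ that every stable lattice in $\R^n$ satisfies $\gamma_s(\cV(L))\ge e^{-C\sqrt s\,n}$, with the constant of \eqref{eq:body}. By (b), it suffices to consider a minimizer. If it is an interior point of the set of stable lattices, as it is for $n=1$, apply (c) and \eqref{eq:body}. If it is a boundary point, apply (b) and the induction hypothesis.

By (a), it follows that $\log\rho_s(L)\le C\sqrt s\,n$ for stable $L$ and $s\le s_0$. For $s>s_0$, Poisson summation gives $\rho_s(L)\le(s/s_0)^n\rho_{s_0}(L)$. So the same bound holds for all $s>0$, with a larger constant.

\textbf{Step 3: General lattices.}
By (a), $\rho_s(L)\le\prod_i\rho_s(L_i/L_{i-1})$. The $i$-th factor is the value of $\rho_{se^{-\mu_i}}$ at a stable lattice of rank $n_i$, and Step 2 applies to it.
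\end{proof}

\subsection{Translation-invariant lattices}

The maps $\chi\mapsto\chi^a$ with $\gcd(a,N)=1$ divide $\widehat G$ into \emph{orbits}. The orbit of a character of order $d$ has $\varphi(d)$ elements. If $f\in\Z^G$, the values of $\hat f$ on this orbit are the Galois conjugates of $\hat f(\chi)\in\Z[e^{2\pi i/d}]$.

We call $U\subseteq\widehat G$ \emph{rational} if it is a union of orbits. For such $U$ put
$$
V_U=\{z\in\R^G:\hat z=0\text{ outside }U\},\qquad \Delta_G(U)=\log\det(\Z^G\cap V_U).
$$
Then $\dim V_U=|U|$. Since $\Q[G]$ is a product of fields, one for each orbit, the span of any translation-invariant sublattice of $\Z^G$ is one of the spaces $V_U$. Every sublattice of $\Z^G$ has determinant at least $1$, because its Gram determinant is a positive integer. In particular $\Delta_G(U)\ge0$.

\begin{lemma}\label{lma:count}
Let $\lambda>0$ and $\varepsilon\ge0$. Let $L\subseteq\Z^G$ be a translation-invariant lattice such that
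$$
\log\det(L\cap V_U)\ge\lambda(|U|-\varepsilon N)
$$
for every rational $U$ with $V_U\subseteq\lspan L$. If $A$ is contained in a coset of $L$ and $\|f\|^2\le\kappa N$ for all $f\in A$, then
$$
\log|A|\le C(1+\kappa)\,\eta^{4/5}N,\qquad \eta\coloneqq2\varepsilon+e^{-\lambda/4}.
$$
\end{lemma}

\begin{proof}
We may assume that $L$ is nonzero. All its slopes are nonnegative. Let $j\ge0$ be the number of slopes smaller than $\lambda/2$. The lattice $L_j$ in \eqref{eq:filtration} is primitive and translation-invariant, so $L_j=L\cap V_U$ for a rational $U$. Then
$$
\lambda(|U|-\varepsilon N)\le\log\det L_j\le\lambda|U|/2,
$$
and hence $\rank L_j\le2\varepsilon N$. Proposition \ref{prop:RM} now gives $\log\rho_s(L)\le C\sqrt s\,\eta N$.

Subtracting one element of $A$ from all elements of $A$ produces $|A|$ vectors of $L$ with squared norm at most $4\kappa N$. Therefore
$$
\log|A|\le\frac{4\pi\kappa N}{s^2}+C\sqrt s\,\eta N.
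$$
Take $s=\eta^{-2/5}$.
\end{proof}

In Section \ref{sec:proof}, the hypothesis of this lemma will be met by imposing congruences on Fourier coefficients. The next definition describes how strong the congruence at each character has to be.

\begin{definition}\label{def:weight}
A \emph{weight} is a function $w:\widehat G\to[0,\infty)$ that is constant on orbits. We write $w(U)=\sum_{\chi\in U}w(\chi)$. A weight is \emph{$(\lambda,\varepsilon)$-admissible} if
$$
\Delta_G(U)+w(U)\ge\lambda(|U|-\varepsilon N)
$$
for every rational $U\subseteq\widehat G$.
\end{definition}

\section{Congruence lattices and bent functions}\label{sec:congruence}

\subsection{A family of lattices with one slope}

Let $p$ be a prime, let $H=(\Z/p\Z)^r$, and put
$$
\zeta=e^{2\pi i/p},\qquad\cO=\Z[\zeta],\qquad\varpi=1-\zeta.
$$
Then $|\cO/\varpi\cO|=p$, and $\zeta^a-\zeta^b$ is a unit multiple of $\varpi$ whenever $a\not\equiv b\pmod p$. We identify $\widehat H$ with $\{0,\dots,p-1\}^r$, so that $\hat z(k)=\sum_{x\in H}z(x)\zeta^{k\cdot x}$, and we write $|k|=k_1+\dots+k_r$.

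Regard $M=\cO^H$ as a lattice of rank $(p-1)|H|$ with the inner product $\sum_x\Tr_{\Q(\zeta)/\Q}(z(x)\overline{z'(x)})$. For an integer $\ell\ge0$ and a set $U\subseteq\widehat H$, define
\begin{align*}
M_\ell&=\{z\in M:\hat z(k)\in\varpi^\ell\cO\text{ for all }k\},\\
M(U)&=\{z\in M:\hat z=0\text{ outside }U\},\\
m_\ell(k)&=\max\{\ell-|k|,0\}.
\end{align*}
The lattices $M_\ell$ are relatives of the Barnes--Wall lattices \cite{BW}. For $p=2$, part (1) below follows from the well-known Smith normal form of the Sylvester--Hadamard matrix.

\begin{lemma}\label{lma:congruence}
The following statements hold.
\begin{enumerate}
\item $\log_p[M:M_\ell]=\sum_{k\in\widehat H}m_\ell(k)$.
\item $\log_p[M(U):M(U)\cap M_\ell]\le\sum_{k\in U}m_\ell(k)$ for every $U\subseteq\widehat H$.
\item Every sublattice $L'\subseteq M_\ell$ satisfies $\det L'\ge(\det M_\ell)^{\rank L'/\rank M}$.
\end{enumerate}
\end{lemma}

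\begin{proof}
(1) and (2). Identify $z\in M$ with the polynomial $Z=\sum_xz(x)X_1^{x_1}\cdots X_r^{x_r}$, of degree less than $p$ in each variable. Then $\hat z(k)=Z(\zeta^{k_1},\dots,\zeta^{k_r})$. The Newton polynomials
$$
P_j=\prod_{i=1}^r\prod_{t=0}^{j_i-1}(X_i-\zeta^t),\qquad j\in\{0,\dots,p-1\}^r,
$$
form an $\cO$-basis of $M$. The value of $P_j$ at $(\zeta^{k_1},\dots,\zeta^{k_r})$ is always divisible by $\varpi^{|j|}$. It vanishes unless $k\ge j$ coordinatewise, and it is a unit multiple of $\varpi^{|j|}$ if $k=j$.

Order $\widehat H$ by increasing $|k|$, breaking ties arbitrarily, and write $Z=\sum_jz_jP_j$. The vector $(\hat z(k))_k$ is obtained from $(\varpi^{|j|}z_j)_j$ by a lower triangular matrix over $\cO$ with units on the diagonal. So, for every initial segment $I$ of the order,
$$
\hat z(k)\in\varpi^\ell\cO\ \text{ for all }k\in I
\quad\Longleftrightarrow\quad
z_k\in\varpi^{m_\ell(k)}\cO\ \text{ for all }k\in I.
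$$
Imposing the congruences one at a time therefore gives a chain of lattices from $M$ to $M_\ell$ in which the step at $k$ has index $p^{m_\ell(k)}$. This proves (1). Intersecting the chain with $M(U)$ cannot increase these indices, and it makes the steps with $k\notin U$ trivial. This proves (2).

(3). Translations of $H$ multiply the values of $\hat z$ by roots of unity, and multiplications by characters permute these values. Both are thus isometries of $M_\ell$.

Let $W$ be a nonzero $\Q$-subspace of $\Q(\zeta)^H$ invariant under these maps. Multiplication by $\zeta$ is a commutator of two of them, so $W$ is a $\Q(\zeta)$-subspace. Every coordinate projection is a $\Q(\zeta)$-linear combination of multiplications by characters. Hence $W$ contains a point mass, and by translation it contains all of them. The action is therefore irreducible over $\Q$. It follows that $M_\ell$ has a single slope, and (3) is \eqref{eq:minslope}.
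\end{proof}

\subsection{Counting bent functions}

\begin{proof}[Proof of Theorem \ref{thm:bent}]
Take $p=2$, $r=n$ and $\ell=n/2$, and put $N=2^n$. Then $M=\Z^H$ with its standard inner product, and $\varpi=2$. A bent function $f$ has $\hat f(k)=\pm2^{n/2}$ for all $k$. Hence $f\in M_{n/2}$, and $\|f\|^2=N$.

Let $\delta=(\det M_{n/2})^{1/N}$. By Lemma \ref{lma:congruence}(1) and Stirling's formula,
$$
\log_2\delta=2^{-n}\sum_{j<n/2}\Big(\frac n2-j\Big)\binom nj
=\frac n4\,2^{-n}\binom n{n/2}=\sqrt{\frac n{8\pi}}+O(1).
$$
The sum telescopes because $(n-2j)\binom nj=(j+1)\binom n{j+1}-j\binom nj$. By Lemma \ref{lma:congruence}(3), Theorem \ref{thm:RSD} applies to the lattice $\delta^{-1}M_{n/2}$. With $t=10(\log N+2)$ we obtain
$$
b_n\,e^{-\pi t^2N/\delta^2}\le\rho_{1/t}(\delta^{-1}M_{n/2})\le\frac32.
$$
Since $t\le Cn$ and $\delta^2\ge c\,2^{\sqrt{n/(2\pi)}}$, the theorem follows.
\end{proof}

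\begin{proof}[Proof of Corollary \ref{cor:tokareva}]
There are at least $2^{2^{n-1}}$ Boolean functions of degree at most $n/2$. The number of sums of at most $k$ bent functions is at most $(b_n+1)^k$. Since $1/3<1/\sqrt{2\pi}$, Theorem \ref{thm:bent} shows that this number is $2^{o(2^n)}$ for $k\le2^{\sqrt n/3}$.
\end{proof}

\subsection{Admissible weights with small support}

The constant weight $w=\lambda$ is always $(\lambda,0)$-admissible. If $G$ has a large elementary abelian subgroup, then almost the same total weight can be placed on a small set of characters.

\begin{proposition}\label{prop:weight}
Suppose that $G$ contains a subgroup $H\cong(\Z/p\Z)^r$ with $r\ge1$, and let $\lambda\ge1$. There is a $(\lambda,0)$-admissible weight $w$ on $\widehat G$ such that
\begin{enumerate}
\item $w(\chi)$ depends only on the restriction of $\chi$ to $H$,
\item $w(\widehat G)\le(\lambda+1)N$,
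\item $w$ is nonzero on at most $Cp^{3/2}\lambda^{1/2}r^{-1/4}N$ characters.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: An inequality on $H$.}
Put $w_\ell=\frac{\log p}{p-1}\,m_\ell$, and let $\lambda_\ell$ be the mean of $w_\ell$ over $\widehat H$. Let $U\subseteq\widehat H$ be rational. The condition that $\hat z$ vanish outside $U$ is defined over $\Q$, so $M(U)=\cO\otimes(\Z^H\cap V_U)$. Consequently
$$
\log\det M(U)=|U|\log\det\cO+(p-1)\Delta_H(U).
$$
Apply Lemma \ref{lma:congruence}(3) to $M(U)\cap M_\ell$, and use parts (1) and (2) for the two indices. The terms containing $\det\cO$ cancel, and division by $p-1$ gives
\begin{equation}\label{eq:H}
\Delta_H(U)+\sum_{k\in U}w_\ell(k)\ge\lambda_\ell|U|.
\end{equation}

\textbf{Step 2: The choice of $\ell$.}
We have $\lambda_0=0$, $0\le\lambda_{\ell+1}-\lambda_\ell\le1$ and $\lambda_\ell\to\infty$. Fix $\ell$ with $\lambda\le\lambda_\ell\le\lambda+1$, and let $\alpha$ be the proportion of $k\in\widehat H$ with $|k|<\ell$.

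For uniform $k$, the variable $|k|$ is a sum of $r$ independent variables whose atoms have mass at most $1/2$. By the Kolmogorov--Rogozin inequality \cite{Rogozin}, it takes each value with probability at most $C/\sqrt r$. The variable $m_\ell(k)$ is a positive integer with probability $\alpha$, so its mean is at least $c\alpha^2\sqrt r$. It follows that $\alpha^2\le Cp\lambda/\sqrt r$.

Let $w_H$ be obtained by averaging $w_\ell$ over each orbit. This changes neither the mean nor the sums over rational sets, and it enlarges the support by a factor of at most $p$. By \eqref{eq:H}, the weight $w_H$ is $(\lambda,0)$-admissible on $\widehat H$.

\textbf{Step 3: Passage to $G$.}
Put $w(\chi)=w_H(\chi|_H)$. Restriction to $H$ is a surjective homomorphism, so $w$ is a weight with properties (1)--(3).

Define a real operator $A$ on $\R^G$ by $\widehat{Az}=e^w\hat z$, and define $A_H$ on $\R^H$ in the same way from $w_H$. Then $A$ is convolution with a function supported on $H$. Hence $A\Z^G$ is an orthogonal sum of copies of $A_H\Z^H$, one for each coset of $H$.

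The first nonzero member of the canonical filtration of $A_H\Z^H$ is translation-invariant. It therefore equals $A_H(\Z^H\cap V_U)$ for some rational $U\subseteq\widehat H$. The logarithm of its determinant is $\Delta_H(U)+w_H(U)\ge\lambda|U|$. So all slopes of $A_H\Z^H$, and hence all slopes of $A\Z^G$, are at least $\lambda$. For rational $U\subseteq\widehat G$, inequality \eqref{eq:minslope} now gives
$$
\Delta_G(U)+w(U)=\log\det A(\Z^G\cap V_U)\ge\lambda|U|.\qedhere
$$
\end{proof}

\section{Partial factorization of Fourier coefficients}\label{sec:ideals}

\subsection{A partition of the solutions of a norm equation}

Let $\cO_d=\Z[e^{2\pi i/d}]$. For the standard facts about these rings we refer to \cite{Washington}. For a nonzero ideal $\fc\subseteq\cO_d$, let $\Nm\fc$ be its norm and $\tau(\fc)$ its number of ideal divisors. For $w>0$ put
$$
T_d(w)=\max\{\tau(\fc):\Nm\fc\le e^{2w\varphi(d)}\}.
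$$
The point of the next lemma is that its bound does not depend on $a$.

\begin{lemma}\label{lma:partition}
Let $d,N\ge1$, $w>0$ and $a\in\cO_d$. The set $\{y\in\cO_d:y\bar y=a\}$ can be partitioned into at most
$$
4d\;\tau(N\cO_d)\;T_d(w)
$$
parts, each of which is either a singleton or is contained in a nonzero ideal $\fa$ with
\begin{equation}\label{eq:strong}
[\fa+N\cO_d:\fa]\ge e^{w\varphi(d)}.
\end{equation}
\end{lemma}

\begin{proof}
If $a=0$ then $y=0$, so assume that $a\ne0$. First sort the solutions by the ideal $\fn=y\cO_d+N\cO_d$, which takes at most $\tau(N\cO_d)$ values. Fix $\fn$ and put $\fy=y\fn^{-1}$. The integral ideal
$$
\fc=\fy\bar\fy=a(\fn\bar\fn)^{-1}
$$
does not depend on $y$.

\textbf{Case 1: $\Nm\fc\le e^{2w\varphi(d)}$.}
There are at most $T_d(w)$ possibilities for $\fy$. Two solutions with the same $\fy$ differ by a unit $u$ with $u\bar u=1$. Complex conjugation commutes with the Galois group, so all conjugates of $u$ have modulus $1$. By Kronecker's theorem $u$ is a root of unity, and there are at most $2d$ of these. We take singletons as the parts.

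\textbf{Case 2: $\Nm\fc>e^{2w\varphi(d)}$.}
Choose a divisor $\fc'$ of $\fc$ that is minimal subject to $\overline{\fc'}=\fc'$ and $\Nm\fc'>e^{2w\varphi(d)}$. Removing one self-conjugate prime factor, or one pair $\fp\bar\fp$, brings the norm down to at most $e^{2w\varphi(d)}$. Hence $\tau(\fc')\le4T_d(w)$. Sort the solutions by the divisor $\fb=\fy+\fc'$ of $\fc'$.

For a prime $\fp$, let $v$, $v'$ and $u$ be the exponents of $\fp$ in $\fy$, $\bar\fy$ and $\fc'$. Then $v+v'\ge u$, and so $\min(v,u)+\min(v',u)\ge u$. Thus $\fc'$ divides $\fb\bar\fb$, and $\Nm\fb\ge e^{w\varphi(d)}$.

Put $\fa=\fn\fb$. Then $y\cO_d\subseteq\fa\subseteq\fn$, which gives $\fa+N\cO_d=\fn$. The index in \eqref{eq:strong} is therefore $\Nm\fb$.
\end{proof}

\subsection{Divisor estimates}

The letter $q$ always denotes a rational prime. We will use the bound
\begin{equation}\label{eq:mertens}
\sum_{q\mid t}\frac{(\log q)^j}{q}\le C(\log\log t)^j,\qquad j=1,2,\quad t\ge16.
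\end{equation}
For the primes $q\le\log t$ it follows from Mertens' theorem. There are at most $\log_2t$ remaining primes, and each contributes at most $C(\log\log t)^j/\log t$.

Write $v_q(N)$ for the exponent of $q$ in $N$, and put
$$
\beta_q=\log q+\log(1+v_q(N)).
$$

\begin{lemma}\label{lma:divisors}
The following estimates hold.
\begin{enumerate}
\item For every $Q\ge3$,
$$
\frac{\log T_d(w)}{\varphi(d)}\le C\Big(Q^2+\frac w{\log Q}\Big).
$$
\item For $d\ge16$,
$$
\frac{\log T_d(w)}{\varphi(d)}\le C\,\frac{w+(\log\log d)^2}{\log d}.
$$
\item With the convention that the minimum equals $1$ when $d=1$,
$$
\frac{\log\tau(N\cO_d)}{\varphi(d)}\le C\sum_{q\mid N}\beta_q\Big(\frac1q+\mathbf 1_{q\nmid d}\Big)\min\Big\{1,\frac{\log q}{\log d}\Big\}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $d=q^kd'$ with $q\nmid d'$. The prime $q$ has ramification index $e=\varphi(q^k)$ in $\cO_d$, and its residue degree $f$ is the order of $q$ modulo $d'$. There are $\varphi(d)/(ef)$ prime ideals above $q$.

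If $q\nmid d$, then $e=1$ and $q^f>d$. If $q\mid d$, then $q^k/2\le e<q^k$ and $\log d\le(k+f)\log q\le2kf\log q$. In the latter case we obtain
\begin{equation}\label{eq:ef}
\frac1{ef}\le\frac{4k}{q^k}\min\Big\{1,\frac{\log q}{\log d}\Big\}.
\end{equation}

(1) and (2). Let $Q\ge3$, and let $P$ be a finite set of prime ideals containing all those of norm less than $Q$. Consider a prime that occurs in $\fc$ with exponent $v$. If it belongs to $P$, use $\log(1+v)\le\log(1+\log Q)+v/\log Q$. Otherwise use $\log(1+v)\le v$. This gives
$$
\log\tau(\fc)\le|P|\log(1+\log Q)+\frac{2\log\Nm\fc}{\log Q}.
$$
For (1), let $P$ consist of the primes of norm less than $Q$, so that $|P|\le Q\varphi(d)$. For (2), take $Q=d$ and let $P$ consist of the primes dividing $d$. Then \eqref{eq:ef} and \eqref{eq:mertens} give $|P|\le C\varphi(d)\log\log d/\log d$.

(3). The left-hand side equals
$$
\sum_{q\mid N}\frac{\log(1+e\,v_q(N))}{ef}.
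$$
If $q\nmid d$, the numerator is at most $\beta_q$, and $1/f\le\min\{1,\log q/\log d\}$. If $q\mid d$, the numerator is at most $k\beta_q$. We then use \eqref{eq:ef} together with $k^2/q^k\le C/q$.
\end{proof}

\section{The number of solutions on a general group}\label{sec:proof}

In this section $h\in\Z^G$ satisfies $\|h\|^2\le\kappa N$. By Parseval's identity, every $f\in\cA(h)$ has $\|f\|=\|h\|$. We write $d(\chi)$ for the order of $\chi\in\widehat G$.

\subsection{Reduction to the choice of a weight}

Let $w$ be a weight. For a character with $w(\chi)>0$ and $d=d(\chi)$, define its \emph{cost} by
$$
\sigma(\chi)=\frac{\log(4d)+\log\tau(N\cO_d)+\log T_d(w(\chi))}{\varphi(d)}.
$$

\begin{proposition}\label{prop:reduction}
If $w$ is $(\lambda,\varepsilon)$-admissible, then
$$
\log|\cA(h)|\le\sum_{\chi:\,w(\chi)>0}\sigma(\chi)+C(1+\kappa)\big(2\varepsilon+e^{-\lambda/4}\big)^{4/5}N.
$$
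\end{proposition}

\begin{proof}
\textbf{Step 1: The classes.}
Choose one representative $\chi$ in each orbit, and write $\cO_\chi=\cO_{d(\chi)}$. For $f\in\cA(h)$, the number $y=\hat f(\chi)\in\cO_\chi$ solves $y\bar y=|\hat h(\chi)|^2$. Whenever $w(\chi)>0$, partition the solutions of this equation by Lemma \ref{lma:partition} with parameter $w(\chi)$.

Put two elements of $\cA(h)$ in the same class if their coefficients lie in the same part for each such $\chi$. An orbit has $\varphi(d(\chi))$ elements, so the logarithm of the number of classes is at most $\sum_{w(\chi)>0}\sigma(\chi)$, the sum being over all characters.

Fix a class and attach an ideal $\fa_\chi\subseteq\cO_\chi$ to each representative. If $w(\chi)=0$, let $\fa_\chi=\cO_\chi$. If $w(\chi)>0$ and the corresponding part is a singleton, let $\fa_\chi=\{0\}$. Otherwise let $\fa_\chi$ be the ideal given by Lemma \ref{lma:partition}. The class lies in a coset of the translation-invariant lattice
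$$
L=\{z\in\Z^G:\hat z(\chi)\in\fa_\chi\text{ for every representative }\chi\}.
$$

\textbf{Step 2: Sublattices of $L$.}
Let $U$ be rational with $V_U\subseteq\lspan L$. Then $\fa_\chi\neq\{0\}$ for all representatives $\chi\in U$. Given any elements $y_\chi\in N\cO_\chi$ for these representatives, the signal
$$
z(g)=\frac1N\sum_{\chi}\Tr_{\Q(\chi)/\Q}\big(y_\chi\overline{\chi(g)}\big)
$$
belongs to $\Z^G\cap V_U$ and satisfies $\hat z(\chi)=y_\chi$. Hence the image of $\Z^G\cap V_U$ in $\prod_\chi\cO_\chi/\fa_\chi$ contains $\prod_\chi(\fa_\chi+N\cO_\chi)/\fa_\chi$. The kernel of this map is $L\cap V_U$. By \eqref{eq:strong},
$$
[\Z^G\cap V_U:L\cap V_U]\ge e^{w(U)}.
$$
Admissibility now gives
$$
\log\det(L\cap V_U)\ge\Delta_G(U)+w(U)\ge\lambda(|U|-\varepsilon N),
$$
and Lemma \ref{lma:count} bounds the size of the class.
\end{proof}

It remains to find an admissible weight of small total cost. Let $E$ be the exponent of $G$, and let $r_q$ be the largest integer $r$ such that $G$ contains $(\Z/q\Z)^r$. The integers $N$ and $E$ have the same prime divisors, and
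\begin{equation}\label{eq:ranks}
v_q(N)\le r_q\log_2E,\qquad \log N\le\big(\max_qr_q\big)\log E.
\end{equation}
For a uniformly random character $\chi$, the primary components of $\chi$ are independent. If $q\mid N$, the event $q\nmid d(\chi)$ says that the $q$-primary component is trivial. Its probability is $q^{-v_q(N)}\le1/q$.

\subsection{Groups of small rank}

Here most characters have large order, and a constant weight on them is cheap.

\begin{proposition}\label{prop:small}
Let $R\ge1$. Suppose that $E\ge16^3$ and that $r_q\le(qR)^{20}$ for all primes $q$. Then
$$
\log|\cA(h)|\le C(1+\kappa)\,N\,\frac{(\log\log E)(\log\log E+\log R)}{\log E}.
$$
\end{proposition}

\begin{proof}
Put $D=E^{1/3}$ and $\lambda=8\log\log E$. Let $w(\chi)=\lambda$ if $d(\chi)\ge D$, and $w(\chi)=0$ otherwise.

The group $\widehat G$ maps onto a cyclic group of order $E$, which has at most $D^2$ elements of order less than $D$. So the proportion of characters of order less than $D$ is at most $\varepsilon\coloneqq E^{-1/3}$. Since $\Delta_G\ge0$, the weight $w$ is $(\lambda,\varepsilon)$-admissible. Moreover,
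$$
\big(2\varepsilon+e^{-\lambda/4}\big)^{4/5}\le\frac C{\log E}.
$$

For $D\le d\le E$ we have $\log(4d)/\varphi(d)\le C/\log E$, and Lemma \ref{lma:divisors}(2) gives
$$
\frac{\log T_d(\lambda)}{\varphi(d)}\le C\,\frac{(\log\log E)^2}{\log E}.
$$
By \eqref{eq:ranks} and the hypothesis, $\beta_q\le C(\log q+\log R+\log\log E)$. Averaging Lemma \ref{lma:divisors}(3) over the characters and using \eqref{eq:mertens}, we obtain
\begin{align*}
\frac1N\sum_{\chi:\,d(\chi)\ge D}\frac{\log\tau(N\cO_{d(\chi)})}{\varphi(d(\chi))}
&\le\frac C{\log D}\sum_{q\mid E}\frac{\beta_q\log q}q\\
&\le C\,\frac{(\log\log E)(\log\log E+\log R)}{\log E}.
\end{align*}
Proposition \ref{prop:reduction} completes the proof.
\end{proof}

\subsection{Groups of large rank}

From now on put $\Lambda=\log\log N$ and $R=e^{\sqrt\Lambda}$.

\begin{proposition}\label{prop:large}
Suppose that $N$ is sufficiently large and that $r_p>(pR)^{20}$ for some prime $p$. Then
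$$
\log|\cA(h)|\le C(1+\kappa)\,N\,\frac{\log\Lambda}{\sqrt\Lambda}.
$$
\end{proposition}

\begin{proof}
Write $r=r_p$ and put $\lambda=4\log\Lambda$, so that $1\le\lambda\le R$. Let $w$ be the weight of Proposition \ref{prop:weight} for a subgroup $(\Z/p\Z)^r$, and let $S$ be its support. Since $pR<r^{1/20}$,
$$
\frac{|S|}N\le C(pR)^{3/2}r^{-1/4}\le Cr^{-1/6}.
$$
The last term in Proposition \ref{prop:reduction} is $C(1+\kappa)N\Lambda^{-4/5}$, which is within the claimed bound. We estimate the three terms of the cost separately.

First, $\log(4d)/\varphi(d)\le C$ for all $d$, so these terms contribute at most $C|S|$.

Second, consider the terms $\log\tau(N\cO_d)/\varphi(d)$. Since $p\le r\le\log_2N$, the prime $q=p$ contributes at most $C\beta_p\le C\Lambda$ to the bound in Lemma \ref{lma:divisors}(3). Membership in $S$ depends only on the $p$-primary component of $\chi$. For a prime $q\ne p$ dividing $N$, the proportion of $\chi\in S$ with $q\nmid d(\chi)$ is therefore at most $1/q$. Also $\beta_q\le\log q+C\Lambda$. By \eqref{eq:mertens}, the total contribution is at most
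$$
C|S|\Big(\Lambda+\sum_{q\mid N}\frac{\log q+\Lambda}q\Big)\le C|S|\Lambda^2.
$$

Third, apply Lemma \ref{lma:divisors}(1) with $Q=r^{1/24}$. The terms $\log T_d(w(\chi))/\varphi(d)$ contribute at most
$$
C|S|r^{1/12}+\frac{C\,w(\widehat G)}{\log r}\le C|S|r^{1/12}+\frac{C(\lambda+1)N}{\log r}.
$$

Adding the three estimates gives
$$
\frac1N\sum_{\chi\in S}\sigma(\chi)\le C\Big(\Lambda^2r^{-1/6}+r^{-1/12}+\frac{\log\Lambda}{\log r}\Big).
$$
Since $\log r\ge20\sqrt\Lambda$, the right-hand side is at most $C\log\Lambda/\sqrt\Lambda$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1). By Proposition \ref{prop:large}, we may assume that $r_q\le(qR)^{20}$ for all primes $q$. Then \eqref{eq:ranks} gives
$$
\log N\le(ER)^{20}\log E\le E^{21}R^{20}.
$$
Taking logarithms shows that $\log E\ge\Lambda/22$ for large $N$. The function $u\mapsto(\log u)(\log u+\sqrt\Lambda)/u$ is decreasing for $u\ge e^2$. Hence the bound of Proposition \ref{prop:small} is at most $C(1+\kappa)N\log\Lambda/\sqrt\Lambda$.

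(2). Here $r_q\le k$ for all $q$, and $N^{1/k}\le E\le N$. Apply Proposition \ref{prop:small} with $k$ in place of $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:theta}]
Let $\omega=e^{2\pi i/\nu}$, and let $\Tr$ be the trace from $\Q(\omega)$ to $\Q$. For $f:G\to\Z[\omega]$ define an integer signal on $G'=G\times\Z/\nu\Z$ by
$$
\tilde f(g,j)=\Tr\big(f(g)\omega^j\big).
$$
The map $f\mapsto\tilde f$ is injective because the trace form is nondegenerate.

For Galois automorphisms $\sigma_1$ and $\sigma_2$, the sum $\sum_j\sigma_1(\omega)^j\sigma_2(\omega)^j$ equals $\nu$ if $\sigma_1$ is the complex conjugate of $\sigma_2$, and it vanishes otherwise. Expanding both traces therefore gives
$$
a_{\tilde f}(u,v)=\nu\Tr\big(a_f(u)\,\omega^v\big).
$$
Every $f\in\cA_\Theta(h)$ takes values in $\Z[\omega]$ and has $a_f=a_h$. So $f\mapsto\tilde f$ maps $\cA_\Theta(h)$ into $\cA(\tilde h)$.

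The number $a_h(0)=\|h\|^2$ is a rational integer. Hence
$$
\|\tilde h\|^2=\nu\varphi(\nu)\|h\|^2\le\varphi(\nu)\kappa\,|G'|,
$$
and Theorem \ref{thm:main}(1) applied to $G'$ gives the estimate. Finally, if $h$ is $\Theta$-valued, then $\cA_\Theta(h)$ consists of all $\Theta$-valued signals with the Fourier modulus of $h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
An indicator function has energy at most $N$, so (1) is Theorem \ref{thm:main}(1) with $\kappa=1$. The autocorrelation of a difference set is determined by its cardinality. The difference sets in $G$ thus fall into at most $N+1$ homometric families, and (2) follows from (1).
\end{proof}

\end{document}
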